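\documentclass{siamltex}

\usepackage{amsfonts}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\vol}{\mathop{\mathrm{vol}}}

\title{Almost Every Solution of the Five-Body Problem Is Global}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the Newtonian five-body problem in $\R^3$, with arbitrary
positive masses, the solution exists for all time for Lebesgue almost every
initial state. This settles the case $n=5$ of the first of Simon's fifteen
problems in mathematical physics, and extends the theorem for $n\le4$ in
[D.~G. Saari, {\em J. Differential Equations}, 26 (1977), pp.\ 80--111].
For larger $n$ we show that the singularities involving at most five bodies
form a null set. The proof follows the density approach to almost global
stability: we construct an integrable function on phase space whose time
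integral diverges along every solution with a noncollision singularity.
\end{abstract}

\begin{keywords}
$n$-body problem, noncollision singularities, density functions,
Liouville's theorem
\end{keywords}

\begin{AMS}
70F10, 70F16, 37N05, 34C11
\end{AMS}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{THE FIVE-BODY PROBLEM}{ALMOST EVERY SOLUTION IS GLOBAL}

\section{Introduction}

Solutions of Newton's equations for $n$ gravitating point masses need not
exist for all time. The obvious obstruction is a collision. Painlev\'e
\cite{painleve} showed that there is no other for $n=3$, and asked whether
more bodies could produce a singularity without colliding. By a theorem of
von Zeipel \cite{zeipel}, such a motion must become unbounded in finite time.
Examples were eventually found by Xia \cite{xia} for five bodies in space,
by Gerver \cite{gerver2} for many bodies in the plane, and by Xue \cite{xue}
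for four bodies in the plane.

It is natural to ask whether these phenomena can be ignored: do the initial
states that lead to a singularity form a set of Lebesgue measure zero? This
is Problem 1A in Simon's list \cite{simon}. Saari proved that collisions are
improbable in this sense for every $n$ \cite{saari1,saari2}, and that
noncollision singularities are improbable for $n=4$ \cite{saari3}. More
recently, Fleischer and Knauf developed a general method based on sequences
of Poincar\'e surfaces of decreasing size \cite{fk1}, and used it to treat
collisions for a large class of potentials \cite{fk2}. Knauf \cite{knauf}
studied asymptotic velocities of four bodies, and Quaschner \cite{quaschner}
treated certain classes of singular solutions of larger systems, under
assumptions on how they split into subsystems. We know of no earlier result
that covers all singular solutions for any $n\ge5$.

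In this paper we answer the question affirmatively for five bodies in $\R^3$
(Theorem \ref{thm:main}). No assumption is made on the masses or on the
shape of the singular motion. In particular the theorem covers both Xia's
nearly collinear solutions and any realization of the triangular mechanism
proposed by Gerver \cite{gerver1}. We also show, for every $n\ge5$, that
outside a null set any singularity must involve at least six bodies
(Theorem \ref{thm:further}).

As singular solutions do exist, no Lyapunov function can exclude them. The
same difficulty arises for almost global stability, where Rantzer
\cite{rantzer} replaced the Lyapunov function by a density. We take our
strategy from van Handel's proof and stochastic extension of that result
\cite{vanhandel}, which combines two observations. By the Liouville formula,
almost every trajectory spends a finite total time in any region on which
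the density is integrable. On the other hand, a trajectory that misbehaves
must cross such a region infinitely often, and each crossing takes a definite
time. We use a weighted form of this argument, in which the crossings are
passages from one velocity scale to the next. Liouville's theorem also
underlies the works of Saari and of Fleischer and Knauf cited above, as well
as Aizenman's criterion for the avoidance of sets \cite{aizenman}. What is
new here is the construction of the weight.

A rough count may help to orient the reader. To generate speeds of order $v$,
three bodies must interact at distances of order $v^{-2}$, and at bounded
total energy such encounters have a phase space flux of order $v^{-5}$. The
other bodies lie within some distance $R=o(v)$. A fourth body with bounded
total angular momentum contributes a factor $Rv$, and this already yields
Saari's theorem. With two extra bodies the factor is $(Rv)^3$, which is too
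large. However, these bodies are fast only because of an earlier encounter,
and tracing them back to it gives an additional geometric constraint. As the
motion of a tight triple may be chaotic, the constraint cannot always be read
off while the triple is together. In that case we count the solution at the
earlier moment when the triple assembles.

The remaining sections are arranged as follows. After fixing notation in
\S\ref{sec:not}, we give in \S\ref{sec:dens} a density criterion and some
estimates that hold for every $n$. In \S\ref{sec:four} we obtain from these a
short proof of Saari's four-body theorem, which displays the method in a
simpler setting. The five-body theorem is proved in \S\ref{sec:main}, and
is extended to larger systems in \S\ref{sec:further}.

\section{Notation}
\label{sec:not}

We consider positions $q_i\in\R^3$ and masses $m_i>0$ that obey
\begin{equation}
\label{eq:newton}
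	\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},
	\qquad r_{ij}=|q_i-q_j|,\qquad i=1,\ldots,n.
\end{equation}
For a set $S$ of bodies, $m_S$ is its mass and $q_S$ its center of mass; we
write $q_{12}$ for $q_{\{1,2\}}$, and so on. The total mass is $M$. For a
triple $T$, the largest and smallest mutual distances in $T$ are $d_T$ and
$\rho_T$. For a pair we set
$$
	e_{ij}=\tfrac12|\dot q_i-\dot q_j|^2-\frac{m_i+m_j}{r_{ij}}.
$$
The energy and the angular momentum are
$$
	H=\sum_i\tfrac12m_i|\dot q_i|^2-\sum_{i<j}\frac{m_im_j}{r_{ij}},
	\qquad J=\sum_im_i\,q_i\times\dot q_i .
$$

By Galilean invariance and Fubini's theorem we may keep the center of mass at
rest at the origin. Let $\X$ be the space of such states $z=(q,\dot q)$ with
all $r_{ij}>0$. The local flow $\phi_t$ of (\ref{eq:newton}) preserves the
Lebesgue measure on $\X$. The solution starting at $z$ exists on a maximal
interval $[0,t^*(z))$. If $t^*<\infty$ it is called {\em singular}, and it
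{\em ends in a collision} if moreover $q(t)$ converges as $t\to t^*$. We will
use one known result.

\begin{theorem}[\cite{saari1,saari2,fk2}]
\label{thm:coll}
For every $n$ and all masses, the initial states whose solution ends in a
collision form a Lebesgue null set.
\end{theorem}

The equations are invariant under time reversal and under the scaling
$q(t)\mapsto a^{-2/3}q(at)$. To prove that almost every solution exists for
all $t\in\R$, it therefore suffices to show that $\{z\in A:t^*(z)<1\}$ is
null for every compact $A\subset\X$. We fix $A$, and choose $C_0$ such that
$A$ lies in the invariant set
$$
	\X_0=\{z\in\X:|H|\le C_0,\ |J|\le C_0\}.
$$
The letters $c,C$ denote positive constants that depend only on the masses,
$A$ and $C_0$, and may change from line to line. The same dependence is
understood in the phrase ``$k$ is large''. Throughout,
$$
	v=2^k,\qquad R=v/k,\qquad k\in\mathbb{N},
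$$
and a dyadic number is one of $1,2,4,\ldots$

\section{Densities and close encounters}
\label{sec:dens}

In this section $n\ge3$ is arbitrary. We begin with the occupation bound in
the form that we need.

\begin{lemma}
\label{lemma:liou}
If $D:\X_0\to[0,\infty]$ is integrable, then
$\int_0^{t^*\wedge1}D(\phi_t(z))\,dt<\infty$ for almost every $z\in\X_0$.
\end{lemma}

\begin{proof}
The map $\phi_t$ is one-to-one and measure preserving on $\{t^*>t\}$, and it
preserves $\X_0$. By Tonelli's theorem
$$
	\int_{\X_0}\int_0^{t^*\wedge1}D(\phi_t(z))\,dt\,dz
	=\int_0^1\int_{\phi_t(\X_0\cap\{t^*>t\})}D(z)\,dz\,dt
	\le\int_{\X_0}D(z)\,dz,
$$
which is finite. \qquad
\end{proof}

The velocity scales are defined by the increasing family of sets
$$
	\Omega_v=\{z\in\X_0:\ d_T>v^{-2}\mbox{ for all triples }T,\quad
	e_{ij}>-20Mv^2\mbox{ for all }i<j\}.
$$
We write $\overline\Omega_v$ for the same set with nonstrict inequalities.
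Speeds are unbounded on $\Omega_v$, because two bodies may come arbitrarily
close. They are nonetheless of order $v$ on average, as a localized version
of the Lagrange--Jacobi identity shows.

\begin{lemma}
\label{lemma:virial}
If a solution lies in $\overline\Omega_v$ during a time interval $I$, then
\begin{equation}
\label{eq:virial}
	\int_I|\dot q|^2dt\le C(v^2|I|+v^{-1}),\qquad
	\int_I|\dot q|\,dt\le C\big(v|I|+(|I|/v)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Call a pair close if $r_{ij}\le\frac14v^{-2}$. Every other body is then at
distance at least $\frac34v^{-2}$ from both of its members, so close pairs
are disjoint. Splitting off their internal energies gives
$$
	H\ge\sum_{\{i,j\}\ \rm close}\frac{m_im_j}{m_i+m_j}\,e_{ij}-Cv^2.
$$
As every $e_{ij}\ge-20Mv^2$, we have $|e_{ij}|\le Cv^2$ for close pairs.

Fix a pair, and let $\xi=q_j-q_i$ and $r=|\xi|$. While the pair is close,
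$|\dot\xi|^2\le C/r$ and $\ddot\xi=-(m_i+m_j)\xi/r^3+O(v^4)$, so that
$$
	\frac{d}{dt}(\xi\cdot\dot\xi)=2e_{ij}+\frac{m_i+m_j}{r}+O(v^2)
	\ge\frac{m_i+m_j}{r}-Cv^2.
$$
Take a smooth $\chi:\R_+\to[0,1]$ that equals $1$ on $[0,\frac18]$ and $0$ on
$[\frac14,\infty)$, and let $g=\chi(v^2r)\,\xi\cdot\dot\xi$. Then
$|g|\le C/v$. The term in $\dot g$ that contains $\chi'$ is at most
$Cv^2r|\dot\xi|^2\le Cv^2$ in absolute value, and $1/r\le8v^2$ wherever
$\chi<1$. Hence $\dot g\ge(m_i+m_j)/r-Cv^2$ throughout $I$, and
$\int_Ir^{-1}dt\le C(v^2|I|+v^{-1})$. Summing over pairs and using
$H\le C_0$ gives the first bound. The second follows by the Cauchy--Schwarz
inequality. \qquad
\end{proof}

Call a solution {\em critical} if it starts in $A$, has $t^*<1$, and for
every $k$ leaves $\Omega_{2^k}$ at a first time $\tau_k<t^*$. We say that $k$
is {\em admissible} for this solution if $|q(t)|\le R$ on $[0,\tau_k]$.

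\begin{lemma}
\label{lemma:adm}
A solution that starts in $A$ and has $t^*<1$ either ends in a collision or
is critical. For a critical solution,
$\sum_{k\ \rm admissible}1/k=\infty$.
\end{lemma}

\begin{proof}
If the solution stays in some $\Omega_v$ up to $t^*$, then
$\int_0^{t^*}|\dot q|\,dt<\infty$ by (\ref{eq:virial}), so $q(t)$ converges.
Otherwise it is critical. In that case let $\Delta_j=\tau_j-\tau_{j-1}$, with
$\tau_0=0$, and let $R_k=\sup_{t\le\tau_k}|q(t)|$. Applying
(\ref{eq:virial}) on each nontrivial interval $[\tau_{j-1},\tau_j]$ gives
$R_k\le C+C\sum_{j\le k}2^j\Delta_j$. Since $\sum_j\Delta_j\le1$, it follows
that $\sum_k2^{-k}R_k<\infty$. But $2^{-k}R_k>1/k$ whenever $k$ is not
admissible, so the sum of $1/k$ over those $k$ is finite. \qquad
\end{proof}

These facts combine to give the criterion that we will apply.

\begin{proposition}
\label{prop:crit}
Suppose that for all large $k$ there is a Borel function $D_k\ge0$ such that
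\begin{equation}
\label{eq:crit}
	\int_{\X_0}D_k\,dz\le\frac Ck,\qquad\qquad
	\int_0^{\tau_k}D_k(\phi_t(z))\,dt\ge c,
\end{equation}
where the second inequality holds for every critical solution for which $k$
is admissible. Then $\{z\in A:t^*(z)<1\}$ is null.
\end{proposition}

\begin{proof}
The function $D=\sum_kD_k/k$ is integrable, and by Lemma \ref{lemma:adm} its
time integral is infinite along every critical solution. Critical solutions
are therefore null by Lemma \ref{lemma:liou}. The others are covered by
Theorem \ref{thm:coll}. \qquad
\end{proof}

Our first candidate for $D_k$ measures the strength of triple encounters.
Given a constant $C_1$, define for each triple $T$
$$
	F_T=v^{-3}d_T^{-3}\quad\mbox{if}\quad
	v^{-2}\le d_T\le\tfrac12,\quad \rho_T\le2v^{-2},\quad
	|\dot q|\le C_1v,\quad |q|\le R,
$$
and $F_T=0$ otherwise.

\begin{lemma}
\label{lemma:cross}
The constant $C_1$ can be chosen so that
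$\sum_T\int_0^{\tau_k}F_T\,dt\ge c$ for every critical solution and every
large admissible $k$.
\end{lemma}

\begin{proof}
As $k$ is large, $A\subset\Omega_{v/2}$. We first find an interval
$I\subset[0,\tau_k]$ and a family $\mathcal T$ of triples, all satisfying
$\rho_T\le2v^{-2}$ on $I$, such that
\begin{equation}
\label{eq:cross}
	\sum_{T\in\mathcal T}\int_Iv^{-3}d_T^{-3}\,dt\ge c.
\end{equation}
There are two ways of leaving $\Omega_v$.

Suppose that $d_T(\tau_k)=v^{-2}$ for some $T$. Let $I$ run from the last
earlier time at which $d_T=2v^{-2}$ to $\tau_k$. Then $|I|\ge cv^{-3}$ by
(\ref{eq:virial}), and (\ref{eq:cross}) holds with $\mathcal T=\{T\}$.

Suppose instead that $e_{ij}(\tau_k)=-20Mv^2$ for some pair. Let $I$ run from
the last earlier time at which $e_{ij}=-10Mv^2$ to $\tau_k$, and let
$\mathcal T$ consist of the triples that contain the pair. On $I$ the vector
$\xi=q_j-q_i$ satisfies $|\xi|\le\frac1{10}v^{-2}$ and
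$|\dot\xi|\le C|\xi|^{-1/2}$. The third body of $T\in\mathcal T$ is at
distance at least $\frac9{10}d_T$ from the segment joining $q_i$ and $q_j$,
so it contributes at most $C|\xi|d_T^{-3}$ to $\ddot\xi$. Thus
$$
	|\dot e_{ij}|\le C|\dot\xi|\,|\xi|\sum_{T\in\mathcal T}d_T^{-3}
	\le Cv^{-1}\sum_{T\in\mathcal T}d_T^{-3}.
$$
As $e_{ij}$ changes by $10Mv^2$ on $I$, we again obtain (\ref{eq:cross}).

The integrand in (\ref{eq:cross}) is at most $v^3$, so $|I|\ge cv^{-3}$. For
a small constant $\varepsilon$, cut $I$ into pieces with lengths between
$\frac12\varepsilon v^{-3}$ and $\varepsilon v^{-3}$. By the second bound in
(\ref{eq:virial}) we may fix $\varepsilon$ so that each $d_T$ varies by at
most a factor $2$ on each piece. By the first bound and Markov's inequality
we may then fix $C_1$ so that $|\dot q|\le C_1v$ on at least half of each
piece. Restricting (\ref{eq:cross}) to those times loses at most a factor
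$16$. Finally, the times at which $d_T>\frac12$ contribute at most $Cv^{-3}$,
and $|q|\le R$ by admissibility. \qquad
\end{proof}

\section{The four-body case}
\label{sec:four}

We now estimate the integral of $F_T$. The two lemmas of this section will be
used again for five bodies. The first quantifies the effect of fixing the
angular momentum.

\begin{lemma}
\label{lemma:ang}
For $a,b>0$ and Borel $f:\R^3\to\R_+$,
\begin{equation}
\label{eq:ang}
	\int_{|y|\le a}\int_{|\eta|\le b}f(y\times\eta)\,d\eta\,dy
	\le4\pi ab\int_{\R^3}\frac{f(\ell)}{|\ell|}\,d\ell .
\end{equation}
In particular, for fixed $\mu,K>0$ and all $\ell_0\in\R^3$,
\begin{equation}
\label{eq:ang2}
	\vol\{(y,\eta):|y|\le a,\ |\eta|\le b,\ |\mu\,y\times\eta+\ell_0|\le K\}
	\le\frac{C_{\mu,K}\,ab}{1+|\ell_0|}.
\end{equation}
\end{lemma}

\begin{proof}
Write $y=r\omega$ with $|\omega|=1$. The component of $\eta$ along $\omega$
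contributes at most $2b$. On the plane $\omega^\perp$ the map
$\eta\mapsto y\times\eta$ has Jacobian $r^2$, which cancels the factor $r^2$
in $dy$. The left side of (\ref{eq:ang}) is thus at most
$2ab\int_{S^2}\int_{\omega^\perp}f$, and
$\int_{S^2}\int_{\omega^\perp}f=2\pi\int f(\ell)|\ell|^{-1}d\ell$. For
(\ref{eq:ang2}) take $f$ to be the indicator of a ball. \qquad
\end{proof}

Let $T=\{1,2,3\}$, and introduce the Jacobi vectors
$$
	\xi=q_2-q_1,\qquad x=q_3-q_{12},
$$
with reduced masses $\mu_0$ and $\mu_1$. Note that $|x|\le d_T$. The
{\em outer variables} $\zeta$ are the positions and velocities of $q_T$ and
of the bodies outside $T$, subject to the center of mass condition. Together
with $(\xi,\dot\xi,x,\dot x)$ they are linear coordinates on $\X$, and
$$
	J=\mu_0\,\xi\times\dot\xi+\mu_1\,x\times\dot x+J_{\rm out}(\zeta).
$$
We will twice use the following observation. If all variables except
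$\dot\xi$ are fixed, the condition $|H|\le C_0$ confines $|\dot\xi|^2$ to an
interval of bounded length. Hence for $b>0$
\begin{equation}
\label{eq:shell}
	\vol\{\dot\xi:|\dot\xi|\le b,\ |H|\le C_0\}\le Cb.
\end{equation}

\begin{lemma}
\label{lemma:triple}
Let $Z$ be a Borel set of outer variables, and let $Z'$ be its part on which
all positions are at most $R$ and all velocities at most $C_1v$ in norm. Then
$$
	\int_{\X_0}F_T\,1_Z(\zeta)\,dz\le Ckv^{-5}\sup_{\ell_0\in\R^3}
	\vol\{\zeta\in Z':|J_{\rm out}(\zeta)+\ell_0|\le C\}.
$$
\end{lemma}

\begin{proof}
By considering the three pairs in $T$ separately, we may assume that
$|\xi|\le2v^{-2}$. Then $|\xi\times\dot\xi|\le C$ on the support of $F_T$, so
$|J_{\rm out}+\mu_1x\times\dot x|\le C$ there. Also
$F_T\le v^{-3}\max(|x|,v^{-2})^{-3}$ and $|x|\le\frac12$. We integrate in the
order $\dot\xi,\xi,\zeta,\dot x,x$. The first integral gives $Cv$ by
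(\ref{eq:shell}), the second $Cv^{-6}$, the third the stated supremum, the
fourth $Cv^3$, and the last $Cv^{-3}\log v$. \qquad
\end{proof}

\begin{theorem}[Saari \cite{saari3}]
For $n=4$, almost every solution exists for all time.
\end{theorem}

\begin{proof}
Here $\zeta=(y,\dot y)$ with $y=q_4-q_T$, and $J_{\rm out}$ is a constant
multiple of $y\times\dot y$. By Lemma \ref{lemma:triple} and (\ref{eq:ang2}),
$\int_{\X_0}F_T\,dz\le Ckv^{-5}Rv=Cv^{-3}$. In view of Lemma
\ref{lemma:cross}, Proposition \ref{prop:crit} applies with
$D_k=\sum_TF_T$. \qquad
\end{proof}

\section{The main result}
\label{sec:main}

We can now state the five-body theorem.

\begin{theorem}
\label{thm:main}
Let $n=5$ and $m_1,\ldots,m_5>0$. For Lebesgue almost every initial state in
$(\R^3)^5\times(\R^3)^5$, the solution of {\rm(\ref{eq:newton})} exists for
all $t\in\R$.
\end{theorem}

The function $D_k$ will have two parts. We define them for $T=\{1,2,3\}$; the
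definitions for other labelings of the bodies are obtained by permutation.
Let
$$
	u=1+|\dot q_4|+|\dot q_5|,\qquad y=q_4-q_T.
$$
As the center of mass is at rest, $|\dot q_T|\le Cu$. We say that bodies $4$
and $5$ are {\em free} if each is at distance at least $1$ from every other
body. While this is so, $q_4$, $q_5$ and $q_T$ have bounded accelerations. We
will also use the decomposition
\begin{equation}
\label{eq:energy}
	H=\mu_0e_{12}+\tfrac12\mu_1|\dot x|^2+K_{\rm out}-U',\qquad
	U'=\sum_{i<j,\ (i,j)\ne(1,2)}\frac{m_im_j}{r_{ij}},
\end{equation}
where $K_{\rm out}\ge c(u-1)^2$ is the kinetic energy of the outer variables.

Let $\Lambda\ge1$ be a constant, to be chosen below. A state is
{\em $T$-aligned} if for at least one of the vectors
$Y\in\{q_4-q_T,\ q_5-q_T,\ q_5-q_4\}$ we have
$$
	|Y\times\dot Y|\le\Lambda v^2/u.
$$
Let $F_T^{\rm al}$ equal $F_T$ on $T$-aligned states and zero elsewhere. This
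is the first part of $D_k$.

\begin{lemma}
\label{lemma:aligned}
For every fixed $\Lambda$ we have
$\int_{\X_0}F_T^{\rm al}\,dz\le C\Lambda/k$.
\end{lemma}

\begin{proof}
Fix one of the three vectors $Y$. Complete it to a pair $Y,Y'$ of Jacobi
vectors for the points $q_T,q_4,q_5$, so that
$J_{\rm out}=\mu\,Y\times\dot Y+\mu'\,Y'\times\dot Y'$ with $\mu,\mu'>0$.
Restrict to $\bar u\le u<2\bar u$, where $\bar u\le Cv$ is dyadic. Then
$|Y|,|Y'|\le CR$ and $|\dot Y|,|\dot Y'|\le C\bar u$. Apply (\ref{eq:ang2})
to $(Y',\dot Y')$ and then (\ref{eq:ang}) to $(Y,\dot Y)$. The volume in
Lemma \ref{lemma:triple} is at most
$$
	C(R\bar u)^2\int_{|\ell|\le\Lambda v^2/\bar u}
	\frac{d\ell}{|\ell|\,|\mu\ell+\ell_0|}\le C\Lambda R^2v^2\bar u,
$$
uniformly in $\ell_0$. Here we used the Cauchy--Schwarz inequality and the
fact that the integral of $|\ell|^{-2}$ over any ball of radius $a$ is at
most $4\pi a$. Summing over $\bar u$ gives $C\Lambda R^2v^3$. Hence
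$\int F_T^{\rm al}\,dz\le C\Lambda k(R/v)^2=C\Lambda/k$. \qquad
\end{proof}

The second part of $D_k$ lives on states in which body $3$ is near a tight
binary $\{1,2\}$, and in which body $3$ or the binary has come from body $4$.
Write
$$
	p=|\dot x|,\qquad w=u+p,\qquad
	\Gamma=\{m_{12}/m_T,\ -m_3/m_T\},
$$
so that $q_3-q_T$ and $q_{12}-q_T$ are the vectors $\gamma x$ with
$\gamma\in\Gamma$. Given a constant $C_2$, let $\mathcal E$ be the set of
states with the following properties:
\begin{enumerate}
\item $|q|\le R$, $\ 1\le|x|\le2$, $\ w\le C_2v$, and $p\ge\max(1,(v/w)^2)$.
\item $|\xi|\le C_2w^{-2}$ and $|\xi|\,|\dot\xi|^2\le C_2$.
\item $|y-\theta(\dot y-\gamma\dot x)|\le C_2$ for some $\theta\in[0,1]$ and
	$\gamma\in\Gamma$.
\end{enumerate}
Define
$$
	G=\frac{p^{5/4}}{(1+p\,|x\times\dot x|)^2}\,1_{\mathcal E}.
$$

\begin{lemma}
\label{lemma:entry}
For every fixed $C_2$ we have $\int_{\X_0}G\,dz\le C/k$, where $C$ may depend
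on $C_2$.
\end{lemma}

\begin{proof}
Fix $\gamma\in\Gamma$, and restrict to $\bar w\le w<2\bar w$ and
$\bar p\le p<2\bar p$, where $\bar w$ and $\bar p$ are dyadic. By property 1
we need only consider
\begin{equation}
\label{eq:range}
	\bar p\le\bar w\le Cv,\qquad \bar p\ge\tfrac18(v/\bar w)^2.
\end{equation}
Let $y'=q_5-q_{1234}$, so that
$J_{\rm out}=\mu\,y\times\dot y+\mu'\,y'\times\dot y'$. Property 2 gives
$|\xi\times\dot\xi|\le C$, and hence
$$
	|\mu'\,y'\times\dot y'+\ell_0|\le C,\qquad
	\ell_0=\mu\,y\times\dot y+\mu_1\,x\times\dot x .
$$
We integrate in four stages.

By property 2 and (\ref{eq:shell}), the variables $(\xi,\dot\xi)$ contribute
$$
	C\int_{|\xi|\le C\bar w^{-2}}|\xi|^{-1/2}d\xi\le C\bar w^{-5}.
$$
By (\ref{eq:ang2}), the variables $(y',\dot y')$ contribute
$CR\bar w/|\ell_0|$.

Next we integrate $1/|\ell_0|$ over $(y,\dot y)$. As
$|\dot y-\gamma\dot x|\le C\bar w$, property 3 shows that for some
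$\theta_j=j/\bar w$ with $j\in\{0,\ldots,\bar w\}$ we can write
$$
	y=\theta_j(\dot y-\gamma\dot x)+h,\qquad |h|\le C.
$$
For each $j$ the substitution $(y,\dot y)\mapsto(h,\dot y)$ has unit
Jacobian, and $y\times\dot y=g\times\dot y$ with $g=h-\theta_j\gamma\dot x$.
Projecting $\ell_0$ onto $g^\perp$ gives
$|\ell_0|\ge\mu|g|\,|\dot y_\perp-\eta_0|$, where $\dot y_\perp$ is the
projection of $\dot y$ and $\eta_0\in g^\perp$ does not depend on $\dot y$.
Therefore
$$
	\int_{|h|\le C}\int_{|\dot y|\le C\bar w}\frac{d\dot y\,dh}{|\ell_0|}
	\le C\bar w^2\int_{|h|\le C}\frac{dh}{|h-\theta_j\gamma\dot x|}
	\le\frac{C\bar w^2}{1+\theta_j\bar p},
$$
where we used $\gamma\ne0$. Since $\bar p\le\bar w$, the sum over $j$ is at
most $C\bar w^3\bar p^{-1}\log(2+\bar p)$.

Finally, $|x\times\dot x|$ is at least the length of the component of
$\dot x$ orthogonal to $x$. The integral of the weight over $(x,\dot x)$ is
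thus at most
$$
	C\bar p^{5/4}\,\bar p\int_0^{2\bar p}\frac{r\,dr}{(1+\bar pr)^2}
	\le C\bar p^{1/4}\log(2+\bar p).
$$

The product of the four contributions is
$$
	C\,\frac R{\bar w}\,\bar p^{-3/4}\log^2(2+\bar p)
	\le C\,\frac R{\bar w}\,\bar p^{-2/3}.
$$
Summing over $\bar p$ in the range (\ref{eq:range}) gives
$C(R/v)(\bar w/v)^{1/3}$. Summing over $\bar w$ then gives $CR/v=C/k$.
\qquad
\end{proof}

It remains to show that whatever part of the time integral of $F_T$ is missed
by $F_T^{\rm al}$ is detected by $G$. We first show that a fast body which is
not aimed accurately at the binary contributes little.

\begin{lemma}
\label{lemma:flyby}
There is a constant $p_0\ge2$ with the following property. Consider a
solution in $\X_0$ for which bodies $4$ and $5$ are free on
$[s,s']\subset[0,1]$. Suppose that at time $s$
$$
	|x|=1,\qquad r_{12}\le\tfrac14,\qquad p\ge p_0,\qquad
	\lambda:=p\,|x\times\dot x|\ge p^{1/8}.
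$$
Then $\int_s^{s'}d_T^{-3}dt\le Cp^3/\lambda^2$, with $p$ and $\lambda$
evaluated at time $s$.
\end{lemma}

\begin{proof}
Let $x_0(t)=x(s)+(t-s)\dot x(s)$. This line is at distance
$\beta=\lambda/p^2\ge p^{-15/8}$ from the origin. Over any interval of length
at most $1$ we therefore have
\begin{equation}
\label{eq:line}
	\int\frac{dt}{|x_0|}\le\frac{C\log p}{p},\qquad
	\int\frac{dt}{|x_0|^2}\le\frac{\pi}{p\beta},\qquad
	\int\frac{dt}{|x_0|^3}\le\frac{2}{p\beta^2}.
\end{equation}
We claim that, if $p_0$ is large enough, then on $[s,s']$
\begin{equation}
\label{eq:boot}
	|x-x_0|\le\tfrac12|x_0|,\qquad r_{12}\le\tfrac14\beta .
\end{equation}
At time $s$ we have $U'\le C$. Hence (\ref{eq:energy}) gives
$e_{12}\le-cp^2$ and $r_{12}\le Cp^{-2}$, so (\ref{eq:boot}) holds strictly
at that time. It suffices to show that if (\ref{eq:boot}) holds on $[s,t]$,
then it holds strictly at $t$.

On $[s,t]$ we have $r_{13},r_{23}\ge\frac14|x_0|$, and so
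$|\ddot x|\le C|x_0|^{-2}+C$. Using $t-t'\le(|x_0(t)|+|x_0(t')|)/p$ and
(\ref{eq:line}), we find
$$
	|x(t)-x_0(t)|\le\int_s^t(t-t')\,|\ddot x(t')|\,dt'
	\le\frac{C|x_0(t)|}{p^2\beta}+\frac{C\log p}{p^2}+C(t-s)^2.
$$
Now $t-s\le\min\{1,(1+|x_0(t)|)/p\}$, which implies
$(t-s)^2\le2|x_0(t)|/p+4/p^2$. As $|x_0(t)|\ge\beta$ and
$p^2\beta\ge p^{1/8}$, we obtain
$$
	|x(t)-x_0(t)|\le Cp^{-1/8}\log p\;|x_0(t)|<\tfrac12|x_0(t)|.
$$
Similarly $|\dot x(t)|\ge p-C/(p\beta)-C\ge p/2$, while
$U'\le C+C/\beta\le Cp^{15/8}$. Thus (\ref{eq:energy}) again gives
$e_{12}\le-cp^2$, and $r_{12}\le Cp^{-2}<\frac14\beta$ at time $t$. This
proves the claim. The lemma follows from $d_T\ge|x|\ge\frac12|x_0|$ and the
last bound in (\ref{eq:line}). \qquad
\end{proof}

The next lemma traces an encounter that is not aligned back to the moment at
which the triple assembled.

\begin{lemma}
\label{lemma:trace}
The constants $\Lambda$ and $C_2$ can be chosen so that the following holds
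for every critical solution and every large admissible $k$. Suppose that at
some time $t\le\tau_k$ we have $F_T>0$ and the state is not $T$-aligned. Then
there are a labeling of the bodies with $T=\{1,2,3\}$ and a time $s<t$ such
that, with $p=|\dot x(s)|$ and $\lambda=p\,|x(s)\times\dot x(s)|$:
\begin{enumerate}
\item Bodies $4$ and $5$ are free on $[s,t]$.
\item $|x(s)|=1$, $\ r_{12}(s)\le\frac14$, and $p_0\le p\le Cv$.
\item The interval $I_s=[s-\frac1{2p},s)$ lies in $[0,\tau_k]$, we have
	$|x|>1$ on $I_s$, and
	$$
		\int_{I_s}G\,dt\ge c\,p^{1/4}(1+\lambda)^{-2}.
	$$
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ do not depend on $\Lambda$. Let $u_0=u(t)$. As
$F_T>0$, we have $u_0\le Cv$. Each of the three vectors $Y$ satisfies
$\Lambda v^2/u_0<|Y\times\dot Y|\le CRu_0$ at time $t$, so $u_0^2\ge cv$.

{\em Step 1: the previous encounter.} Bodies $4$ and $5$ cannot have been
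free throughout $[0,t]$, as this would give $u_0\le C$. Let $s_0\le t$ be the
last time at which one of them is at distance at most $1$ from another body.
The accelerations of $q_4,q_5,q_T$ are bounded on $(s_0,t)$. Hence for each
of the three vectors $Y$
$$
	Y(t)=Y(s_0)+(t-s_0)\dot Y(t)+O(1),
$$
and $|Y\times\dot Y|(t)\le Cu_0(1+|Y(s_0)|)$. The state is not aligned and
$v/u_0\ge c$, so for $\Lambda$ large enough
$$
	|Y(s_0)|\ge c\Lambda(v/u_0)^2\ge c\Lambda .
$$
In particular, the encounter at $s_0$ is not between bodies $4$ and $5$.
After exchanging these if necessary, body $4$ is at distance at most $1$ from
a member of $T$ at time $s_0$. Since body $4$ is far from $q_T$, it follows
that
\begin{equation}
\label{eq:wide}
	d_T(s_0)\ge c\Lambda(v/u_0)^2.
\end{equation}
As $d_T(t)\le\frac12$, we have $s_0<t$, and bodies $4$ and $5$ are free on
$[s_0,t]$.

{\em Step 2: the binary.} On $[s_0,t]$ we have $u=u_0+O(1)$. The kinetic
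energy is thus at least $cv$, while the magnitude of the potential energy is
at most $C+C/\rho_T$. Hence $\rho_T\le C/v<\frac14$ on this interval. Label
$T$ so that $r_{12}(s_0)=\rho_T(s_0)$. Then $|x(s_0)|$ obeys the lower bound
(\ref{eq:wide}) with a smaller $c$, and $|x(t)|\le\frac12$. Let
$s\in(s_0,t)$ be the first time after $s_0$ at which $|x|=1$.

As long as $|x|\ge1$ and $r_{12}\le\frac14$, we have
$r_{13},r_{23}\ge\frac34$, which forces $r_{12}=\rho_T<\frac14$. By
continuity $r_{12}<\frac14$ on all of $[s_0,s]$. On this interval, therefore,
$U'\le C$ and $|\ddot x|\le C$. As $s-s_0\le1$, we obtain
\begin{equation}
\label{eq:fast}
	p\ge|x(s_0)|-C\ge c\Lambda(v/u_0)^2\ge c\Lambda .
\end{equation}
We take $\Lambda$ so large that $p\ge p_0$, that $|x(s_0)|>2$, and that
$p/2\le|\dot x|\le2p$ on $[s_0,s]$. Then $I_s\subset[s_0,s]$, and
$1<|x|\le2$ on $I_s$.

{\em Step 3: the solution lies in $\mathcal E$ during $I_s$.} On $[s_0,s]$ we
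have $w\ge u_0/2\ge c\sqrt v$ and $U'\le C$, so (\ref{eq:energy}) gives
$e_{12}\le-cw^2$. This yields property 2 of $\mathcal E$. Together with
$e_{12}\ge-20Mv^2$ it also yields $w\le Cv$, and hence $p\le Cv$. By
(\ref{eq:fast}) and $w\ge u_0/2$, we have $|\dot x|\ge\max(1,(v/w)^2)$ if
$\Lambda$ is large enough. Finally $|q|\le R$ by admissibility, so property 1
holds on $I_s$.

At time $s_0$, body $4$ is within distance $\frac54$ of $q_3$ or of $q_{12}$.
That is, $|y-\gamma x|\le\frac54$ at that time for some $\gamma\in\Gamma$.
The vector $y-\gamma x$ has bounded acceleration on $[s_0,s]$, and
$|x|\le2$ on $I_s$. Thus property 3 holds at each $t'\in I_s$, with
$\theta=t'-s_0$. This fixes $C_2$.

On $I_s$ the derivative of $x\times\dot x$ is bounded, so $x\times\dot x$
changes by at most $C/p$. Consequently $G\ge c\,p^{5/4}(1+\lambda)^{-2}$ on
$I_s$, and the last assertion follows. \qquad
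\end{proof}

{\em Proof of Theorem \ref{thm:main}}.
Fix $\Lambda$ and $C_2$ as in Lemma \ref{lemma:trace}. For a labeling
$\sigma$ of the bodies, let $G_\sigma$ be the corresponding version of $G$,
and set
$$
	D_k=\sum_TF_T^{\rm al}+\sum_\sigma G_\sigma .
$$
The first condition in (\ref{eq:crit}) holds by Lemmas \ref{lemma:aligned}
and \ref{lemma:entry}.

To verify the second, take a critical solution and a large admissible $k$. By
Lemma \ref{lemma:cross} there is a triple $T$ with
$\int_0^{\tau_k}F_T\,dt\ge c_0$, where $c_0\in(0,1]$ is a constant. If
$\int_0^{\tau_k}F_T^{\rm al}\,dt\ge c_0/2$ we are done, so assume the
contrary.

Call a pair $(\sigma,s)$ an {\em entry} if it is produced by Lemma
\ref{lemma:trace} from some time $t$, for this triple $T$. For fixed
$\sigma$, the intervals $I_s$ of distinct entries are disjoint: indeed
$|x|=1$ at every entry time, whereas $|x|>1$ on every $I_s$. Their lengths
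are at least $c/v$, so there are finitely many entries. For each entry let
$[s,s']$ be the longest interval in $[s,\tau_k]$, starting at $s$, on which
the two bodies outside $T$ are free. Put
$$
	a(\sigma,s)=\int_s^{s'}F_T\,dt.
$$
These intervals cover all times in $[0,\tau_k]$ at which
$F_T\ne F_T^{\rm al}$. Hence $\sum a(\sigma,s)\ge c_0/2$, and so also
\begin{equation}
\label{eq:sum}
	\sum_{\rm entries}\min\{1,a(\sigma,s)\}\ge c_0/2.
\end{equation}
We claim that each entry satisfies
\begin{equation}
\label{eq:charge}
	\min\{1,a(\sigma,s)\}\le C\,p^{1/4}(1+\lambda)^{-2}.
\end{equation}
If $\lambda\le p^{1/8}$, then $p^{1/4}(1+\lambda)^{-2}\ge\frac14$ and there
is nothing to prove. Otherwise Lemma \ref{lemma:flyby} gives
$a(\sigma,s)\le C(p/v)^3\lambda^{-2}\le C\lambda^{-2}$, which implies
(\ref{eq:charge}).

Combining (\ref{eq:sum}), (\ref{eq:charge}) and the last part of Lemma
\ref{lemma:trace}, we obtain
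$$
	\sum_\sigma\int_0^{\tau_k}G_\sigma\,dt
	\ge\sum_{\rm entries}\int_{I_s}G_\sigma\,dt\ge c.
$$
Both conditions in (\ref{eq:crit}) therefore hold. The theorem follows from
Proposition \ref{prop:crit} and the reductions in \S\ref{sec:not}.
\qquad\endproof

\section{Further results}
\label{sec:further}

The estimates above tolerate bounded external forces, which leads to a
statement for any number of bodies. We say that body $i$ {\em takes part} in
a singularity at time $t^*$ if
$\liminf_{t\to t^*}\min_{j\ne i}r_{ij}(t)=0$.

\begin{theorem}
\label{thm:further}
Let $n\ge5$ and $m_1,\ldots,m_n>0$. The initial states in
$(\R^3)^n\times(\R^3)^n$ whose solution has a singularity in which at most
five bodies take part form a Lebesgue null set.
\end{theorem}

\begin{proof}
By scaling, relabeling and taking countable unions, it suffices to consider
the solutions that start in a fixed compact collision-free set, have $t^*<1$,
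and satisfy $r_{ij}\ge\delta$ on $[0,t^*)$ whenever $\max(i,j)>5$. Here
$\delta>0$ is fixed, and constants may now depend on it.

Write the state as $(z,z')$. The component $z$ is the state of bodies
$1,\ldots,5$ relative to their own center of mass. The component $z'$
consists of the positions and velocities of that center of mass and of the
remaining bodies. All the points recorded in $z'$ have bounded
accelerations, so $z'(t)$ stays in a fixed bounded set $B$ and converges as
$t\to t^*$. The energy and angular momentum of $z$ differ by bounded amounts
from those of the whole system. Hence $z(t)$ starts in a compact set $A$ and
stays in the five-body set $\X_0$, for a suitable $C_0$. It solves the
five-body equations with an additional bounded term in each acceleration.

We check that the pathwise estimates remain valid for $z(t)$. Lemmas
\ref{lemma:virial}, \ref{lemma:flyby} and \ref{lemma:trace} use the equations
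of motion only through bounds that already allow a bounded additional
acceleration. Lemma \ref{lemma:adm} uses only Lemma \ref{lemma:virial}. In
Lemma \ref{lemma:cross}, the derivative $\dot e_{ij}$ acquires a term bounded
by $C|\dot q|$. By (\ref{eq:virial}) its integral is at most $Cv$, which is
negligible compared with the total change $10Mv^2$.

Thus either all positions converge as $t\to t^*$, a null event by Theorem
\ref{thm:coll}, or $\int_0^{t^*}D(z(t))\,dt=\infty$, where $D=\sum_kD_k/k$ is
the function constructed in \S\ref{sec:main}. But
$D(z)1_{\X_0}(z)1_B(z')$ is integrable on the full phase space, whose
Lebesgue measure is preserved by the $n$-body flow. The proof of Lemma
\ref{lemma:liou} shows that the second alternative is null as well. \qquad
\end{proof}

{\em Remark.} We have not settled Simon's problem for $n\ge6$. Each further
body that takes part can multiply the volumes in Lemmas \ref{lemma:aligned}
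and \ref{lemma:entry} by as much as $(Rv)^3$, and a single earlier encounter,
located to within distance of order one, no longer compensates for this. Our
results also say nothing about the planar five-body problem with its own
Lebesgue measure, where the volume exponents are less favorable.

\end{document}
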